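\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\cl}{\operatorname{cl}_\tau}

\title{A Tits alternative for distal flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the enveloping group of a distal flow of a compactly generated group contains a non-Abelian free group or is solvable-by-profinite.
For a minimal distal homeomorphism we obtain a trichotomy: the enveloping group is nilpotent, or solvable with a free subsemigroup, or it has a free subgroup.
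The first case occurs exactly for pro-nilsystems of finite order, and the first two together exactly for factors of finite towers of Abelian group extensions.
There are corresponding results for point-distal flows.
The main tool is an analogue, for arbitrary group words, of Veech's description of the equicontinuous structure relation.
It also gives the sharp bound $2^d-1$ for the length of the Furstenberg tower when the enveloping group has derived length $d$.
\end{abstract}
\maketitle

In what follows $T$ is a topological group, and a \emph{flow} $(X,T)$ is a jointly continuous left action of $T$ on a compact Hausdorff space $X$.
Metrizability is assumed only where we say so.
The \emph{enveloping semigroup} $\E(X,T)$ is the closure of the acting transformations in $X^X$.
A point is \emph{distal} if it is proximal only to itself, a flow is distal if all of its points are, and a minimal flow is \emph{point-distal} if it has a distal point.
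By a theorem of Ellis a flow is distal if and only if $\E(X,T)$ is a group, and left multiplication by $T$ then turns this group into a minimal distal flow.

Neighborhoods of the diagonal are called \emph{entourages}.
An extension $\pi:X\to Y$ of minimal flows is \emph{equicontinuous} if for every entourage $\alpha$ there is an entourage $\beta$ such that $(x,x')\in\beta$ and $\pi x=\pi x'$ imply $(tx,tx')\in\alpha$ for all $t\in T$.
It is a \emph{group extension} if $Y=X/K$ for a compact group $K$ acting freely and continuously by automorphisms, and it is \emph{almost one-to-one} if some fiber is a single point.
For $T=\Z$, a \emph{pro-nilsystem of order $d$} is an inverse limit of minimal translations on $d$-step nilmanifolds.
The group $T$ is \emph{compactly generated} if some compact subset generates it algebraically.
By a free subgroup or subsemigroup we always mean one of rank two, and a \emph{law} of a group is a non-trivial reduced word which vanishes identically on it.
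We shall often use that a free subgroup of a quotient group can be lifted.

Our subject is the dynamical information carried by the identities which hold in the enveloping semigroup.
Auslander, Greschonig and Nagar \cite{AGN} considered the identity of almost automorphy: $t_ix\to z$ implies $t_i^{-1}z\to x$.
They proved that it holds at every point exactly when $\E(X,T)$ is a compact topological group, and that for a transitive flow this amounts to equicontinuity.
For minimal homeomorphisms it is classical that commutativity of $\E(X,T)$ also characterizes equicontinuity.
Nilpotency was studied by Glasner \cite{Gl93}, Donoso \cite{Do}, and Qiu and Zhao \cite{QZ}.
The last two papers identify the pro-nilsystems of order $d$ by the vanishing of a lower central series in which a closure is taken at every step.
These closures matter, because multiplication in $\E(X,T)$ is continuous on one side only.
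Indeed, for $T=\Z$ the whole enveloping group is the closure of a cyclic subgroup.

We regard the enveloping group as an abstract group, and show that it obeys the alternatives which are known from Tits \cite{Ti} for linear groups and from Rosenblatt \cite{Ro} for finitely generated solvable groups.

\begin{theorem}\label{th:tits}
Let $(X,T)$ be a distal flow with $T$ compactly generated, and suppose that $\E=\E(X,T)$ has no free subgroup.
Then the Furstenberg tower of the flow $(\E,T)$ is finite, and all of its structure groups except the first are connected and Abelian.
Moreover $\E$ has a solvable normal subgroup with profinite quotient.
If $T$ is solvable or connected, then $\E$ is solvable.
\end{theorem}

\begin{theorem}\label{th:tri}
For a minimal distal metric flow $(X,\Z)$ exactly one of the following holds.
\begin{enumerate}
\item $\E(X,\Z)$ is nilpotent, and $X$ is a pro-nilsystem of finite order.
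\item $\E(X,\Z)$ is solvable and has a free subsemigroup. The flow $X$ is a factor of a finite tower of Abelian group extensions of the trivial flow, but it is not a pro-nilsystem of finite order.
\item $\E(X,\Z)$ has a free subgroup, and $X$ is not a factor of such a tower.
\end{enumerate}
\end{theorem}

We shall derive both theorems from results on point-distal flows, Theorems \ref{th:words}, \ref{th:pd} and \ref{th:mw} below.
The first two of these hold for every group $T$ and require no invariant measure.

We need some of the algebraic theory of minimal flows.
The Stone--\v Cech compactification $\beta T$ of the discrete group $T$ acts on every flow.
Fix a minimal left ideal $M\subset\beta T$ and an idempotent $u\in M$, and let $G$ be the group $uM$.
It permutes the set $uX=\{x\in X:ux=x\}$, transitively if $X$ is minimal.
The points of $uX$ have minimal orbit closures, and $uX$ contains all distal points.
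If $s\in\beta T$ maps one point of $uX$ to another, then so does $usu\in G$.
A \emph{tuple} will be a finite or countable, possibly empty, family $y$ of points of $uX$.
We let $T$ and $G$ act coordinatewise on tuples and write $G_y$ for the stabilizer of $y$ in $G$.

For $p\in\beta T$ and $A\subset M$ let $p\circ A$ be the set of all limits of nets $t_ia_i$ with $t_i\in T$, $t_i\to p$, and $a_i\in A$.
This set is closed and contains $pA$, and $p\circ(q\circ A)=(pq)\circ A$.

\begin{fact}[\cite{EGS}, \cite{Gl76}; cf.\ also \cite{Gl07}, Section 1]\label{f:tau}
The formula $\cl A=G\cap(u\circ A)=u(u\circ A)$ defines a compact $T_1$ topology on $G$, the $\tau$-topology.
Translations and inversion are $\tau$-continuous, and the stabilizers $G_y$ are $\tau$-closed.
For a $\tau$-closed subgroup $F$ let $H(F)$ be the intersection of the $\tau$-closures of all $\tau$-neighborhoods of $u$ in $F$.
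This is a $\tau$-closed subgroup, invariant under all topological automorphisms of $F$, and $F/H(F)$ is a compact Hausdorff topological group.
If $T$ is Abelian, then so is $G/H(G)$.
\end{fact}

\begin{defi}
Put $H^0=G$ and $H^{n+1}=H(H^n)$; these are normal subgroups of $G$.
The \emph{Ellis group} $\G(X)$ of a minimal flow is the group of permutations of $uX$ induced by $G$, and $\G^n(X)$ denotes the image of $H^n$ in it.
The \emph{height} of $X$ is the least $n$ for which $\G^n(X)$ is trivial, and it is infinite if there is no such $n$.
\end{defi}

The Ellis group is isomorphic to the subgroup $u\E(X,T)u$ of the enveloping semigroup, and for a distal flow it equals $\E(X,T)$.
Since $H^n$ is normal and $G$ is transitive on $uX$, the height is at most $n$ as soon as one $H^n$-orbit in $uX$ is a single point.
For a distal flow a finite height is the length of the Furstenberg tower:

\begin{fact}[\cite{Fu63}, \cite{Na}, \cite{EGS}, \cite{El78}]\label{f:tower}
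For a minimal distal flow $X$ the orbit spaces $X/H^n$ are factors of $X$, and $X/H^{n+1}$ is the largest factor of $X$ which is an equicontinuous extension of $X/H^n$.
If $X$ is the enveloping group of a distal flow, then $X/H^{n+1}\to X/H^n$ is a group extension by the compact group $K_n=\G^n(X)/\G^{n+1}(X)$.
\end{fact}

We also use that the distal points of a point-distal metric flow form a residual set \cite{El73}, and that a homomorphism of minimal flows is \emph{semi-open}: it maps non-empty open sets to sets with non-empty interior.
The next proposition says that countably many constraints on an element of $G$ can be paid for by going down one step in the tower.

\begin{proposition}\label{prop:key}
Let $(X,T)$ be a point-distal metric flow, let $x$ and $y$ be tuples, and let $F\subset G$ be a $\tau$-closed subgroup.
Then there exists $x'\in Fx$ with $H(F)x'\subset G_y\,x'$.
\end{proposition}

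\begin{proof}
Let $\Omega$ be the closure of $\{t(y,fx):t\in T,\ f\in F\}$ in the appropriate countable power of $X$.
It is a compact metric flow in which the union of the minimal sets is dense.
Every non-empty open subset of $\Omega$ thus meets a minimal set, whence each coordinate projection $\Omega\to X$ is semi-open.
It follows that all coordinates of a generic point of $\Omega$ are distal.
Fix a countable base of $\Omega$.
For a basic open set $O$ the boundary of the open set $TO$ is nowhere dense.
We can therefore choose $\omega\in\Omega$ which lies on none of these boundaries and satisfies $u\omega=\omega$.

First we show that $\omega=g(y,fx)$ for some $g\in G$ and $f\in F$.
Write $\omega=\lim t_i(y,f_ix)$ and pass to a subnet with $t_i\to p\in\beta T$ and $t_if_i\to r\in p\circ F$.
Then $\omega=(py,rx)$.
Put $g=upu$ and $f=g^{-1}r$, both elements of $G$.
From $u\omega=\omega$ we get $\omega=(gy,urx)=g(y,fx)$.
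Since $F\subset u\circ F$ and $g^{-1}pu=u$, we have
\begin{equation*}
f\in(g^{-1}p)\circ F\subset(g^{-1}p)\circ(u\circ F)=u\circ F,
\end{equation*}
and so $f\in\cl F=F$.

Next, for every open $O\subset\Omega$ the set
\begin{equation*}
F_O=\{f'\in F:(y,f'x)\in TO\}
\end{equation*}
is $\tau$-open in $F$.
Indeed, an element $f'$ of $\cl(F\setminus F_O)$ is a limit of $t_ic_i$ with $t_i\to u$ and $c_i\in F\setminus F_O$.
Then $(y,f'x)=\lim t_i(y,c_ix)$ belongs to the closed invariant set $\Omega\setminus TO$.

Now let $h\in H(F)$ and $\omega'=g(y,hfx)\in\Omega$.
Let $O\ni\omega$ and $O'\ni\omega'$ be basic open sets.
The points $\omega$ and $\omega'$ lie in the orbit closures of $(y,fx)$ and $(y,hfx)$, so $f\in F_O$ and $hf\in F_{O'}$.
Thus $F_Of^{-1}$ and $F_{O'}f^{-1}$ are $\tau$-neighborhoods in $F$ of $u$ and of $h$, and they intersect by the definition of $H(F)$.
Hence $TO\cap TO'\neq\emptyset$, that is, $O\cap TO'\neq\emptyset$.
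As $O$ was arbitrary, $\omega\in\overline{TO'}$, and the choice of $\omega$ gives $\omega\in TO'$.
As $O'$ was arbitrary, $\omega'$ lies in the orbit closure of $\omega$.
Both points are fixed by $u$, so $\omega'=k\omega$ with $k\in G$.
The element $g^{-1}kg$ fixes $y$ and maps $fx$ to $hfx$.
Since $f$ does not depend on $h$, the tuple $x'=fx$ is as required.
\end{proof}

\begin{remark*}
The separation argument with $H(F)$ is a familiar one in the structure theory of minimal flows (cf.\ \cite{EGS}, \cite{Ve77}).
The principle that each new coordinate costs one step of the distal tower is due to Furstenberg \cite{Fu77}, and its topological form to Glasner \cite{Gl94}.
\end{remark*}

Veech \cite{Ve68} proved, for minimal metric flows of Abelian groups, that the fiber through $x$ over the maximal equicontinuous factor consists of the points $y$ for which there are $t_i$ and $z$ with $t_ix\to z$ and $t_i^{-1}z\to y$.
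In \cite{AGN} this is extended to minimal metric flows with an invariant measure.
Thus a single iterated limit sweeps out a whole fiber of the first stage of the tower.
We show that every group word does the same at some finite stage.

\begin{defi}
A letter is an \emph{outer commutator of weight} $1$.
If $c_1$ and $c_2$ are outer commutators of weights $k_1$ and $k_2$ in disjoint sets of letters, then $c_1^{-1}c_2c_1c_2^{-1}$ is an outer commutator of weight $k_1+k_2$.
\end{defi}

\begin{theorem}\label{th:words}
Let $(X,T)$ be a point-distal metric flow, let $x\in uX$, and let $w$ be a non-trivial reduced word of length $\ell$ in $r$ letters.
Then the set $\{w(g)x:g\in G^r\}$ contains an orbit of $H^{\ell-1}$.
If $w$ is an outer commutator of weight $k$, then it contains $H^{k-1}x$.
\end{theorem}

For later use we prove the first statement with constraints.
We change the value of one letter at a time along the trajectory of the word.
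This method is taken from Ab\'ert \cite{Ab}, who applied it to permutation groups in which the stabilizer of a finite set fixes no further point.

\begin{lemma}\label{l:words}
Let $X$, $x$ and $w$ be as in the theorem, and let $g\in G^r$.
Suppose that $H^nx\subset G_y\,x$ for a tuple $y$ and an integer $n\geq0$.
Call $g'\in G^r$ \emph{admissible} if $g'_i\in G_y\,g_i\,G_y$ for all $i$.
Then the set of points $w(g')x$ with $g'$ admissible contains an orbit of $H^{n+\ell-1}$.
\end{lemma}

\begin{proof}
Write $w=s_\ell\cdots s_1$, where each $s_j$ is a letter or the inverse of a letter.
Put $x_0(g')=x$ and $x_j(g')=s_j(g')x_{j-1}(g')$.
We show by induction on $j=1,\dots,\ell$ that there is an admissible $g'$ whose points $x_i=x_i(g')$ satisfy
\begin{equation}\label{eq:ind}
H^{n+j-1}x_{j-1}\subset G_z\,x_{j-1},\qquad\text{where }z=(y,x_0,\dots,x_{j-2}).
\end{equation}
For $j=1$ this is the hypothesis.

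Suppose that \eqref{eq:ind} holds.
For $\kappa\in G_z$ define $g^\kappa$ by changing only the entry of $g'$ which belongs to $s_j$, in such a way that $s_j(g^\kappa)=s_j(g')\kappa$.
Then $g^\kappa$ is admissible, and we check that $x_i(g^\kappa)=x_i$ for $i<j$.
If $s_i=s_j$, then $s_i(g^\kappa)x_{i-1}=x_i$ because $\kappa$ fixes $x_{i-1}$.
If $s_i=s_j^{-1}$, then $i\leq j-2$ since $w$ is reduced.
So $\kappa$ fixes $x_i$ and $s_j(g^\kappa)x_i=x_{i-1}$, which again means that $s_i(g^\kappa)x_{i-1}=x_i$.
The other steps are not affected.

By \eqref{eq:ind} and the normality of $H^{n+j-1}$, the points $x_j(g^\kappa)=s_j(g')\kappa x_{j-1}$ cover the orbit $H^{n+j-1}x_j$.
For $j=\ell$ this proves the lemma.
For $j<\ell$, Proposition \ref{prop:key} provides a point $x'$ in this orbit with $H^{n+j}x'\subset G_{(y,x_0,\dots,x_{j-1})}\,x'$.
Choosing $\kappa$ with $x_j(g^\kappa)=x'$ we obtain \eqref{eq:ind} for $j+1$.
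\end{proof}

\begin{proof}[Proof of Theorem \ref{th:words}]
The first statement is the lemma with $y$ empty and $n=0$.
For an outer commutator $c$ and a subgroup $B\subset G$, let $c(B)$ be the set of values of $c$ with all letters in $B$.
We prove two assertions together, by induction on the weight $k$ of $c$.
\begin{itemize}
\item[(a)] $H^{k-1}x\subset c(G)x$ for every $x\in uX$.
\item[(b)] For every $x\in uX$, every tuple $y$ and every $n\geq0$ there is $x'\in H^nx$ with $H^{n+k}x'\subset c(G_y)x'$.
\end{itemize}
For $k=1$ assertion (a) is trivial and (b) is Proposition \ref{prop:key}.

Let $c=c_1^{-1}c_2c_1c_2^{-1}$, and suppose that $H^mx_1\subset c_1(G_y)x_1$ for some $x_1$, $y$ and $m$.
By (b) for $c_2$ there is $x_2\in H^mx_1$ with $H^{m+k_2}x_2\subset c_2(G_{(y,x_1)})x_2$.
Fix $\mu\in c_1(G_y)$ with $\mu x_1=x_2$.
Every $\nu\in c_2(G_{(y,x_1)})$ fixes $x_1$, so
\begin{equation*}
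\mu^{-1}\nu\mu\nu^{-1}x_1=\mu^{-1}\nu x_2 .
\end{equation*}
As $\nu$ varies, these points cover $\mu^{-1}H^{m+k_2}x_2=H^{m+k_2}x_1$.
Hence $H^{m+k_2}x_1\subset c(G_y)x_1$.
Starting from (a) for $c_1$, with $y$ empty and $m=k_1-1$, we obtain (a) for $c$.
Starting from (b) for $c_1$, with $m=n+k_1$, we obtain (b) for $c$.
\end{proof}

\begin{cor}\label{cor:height}
Let $(X,T)$ be a point-distal metric flow.
If $\G(X)$ has a law of length $\ell$, then the height of $X$ is at most $\ell-1$.
If $\G(X)$ is solvable of derived length $d$, then the height is at most $2^d-1$.
\end{cor}

\begin{proof}
The values of a law at $x$ reduce to the point $x$.
A solvable group of derived length $d$ has an outer commutator of weight $2^d$ as a law.
\end{proof}

\begin{example}\label{ex:weyl}
For irrational $\theta$ consider the map
\begin{equation*}
(x_1,\dots,x_s)\mapsto(x_1+\theta,\,x_2+x_1,\,\dots,\,x_s+x_{s-1})
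\end{equation*}
of the $s$-torus.
This is a minimal $s$-step nilsystem, and its Furstenberg tower adds one coordinate at a time, so the height is $s$.
The enveloping group is nilpotent of class at most $s$ \cite{Do}.
For $s=2^d-1$ its derived length is therefore at most $d$, and the second bound in the corollary is attained.
\end{example}

So far the elements which violate a word have depended on that word.
A second use of Proposition \ref{prop:key} lets one pair of elements violate all words.

\begin{theorem}\label{th:pd}
Let $(X,T)$ be a point-distal metric flow whose Ellis group has no free subgroup.
Then $X$ has finite height, and $\G^1(X)$ has a law.
\end{theorem}

\begin{lemma}\label{l:param}
Let $(X,T)$ be a point-distal metric flow and $\xi$ a finite tuple.
Then there is a tuple $y$ such that $g\zeta\in H^1\zeta$ for all $g\in G_y$ and all $\zeta\in G\xi$.
\end{lemma}

\begin{proof}
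The orbit closure $Z$ of $\xi$ is minimal, and $uZ=G\xi$.
The coordinate projections of $Z$ are semi-open, so $Z$ has a countable dense subset $D$ all of whose coordinates are distal.
Let $y$ list these coordinates, and put $S=\{g\in G:g\xi\in D\}$.
Then $D=S\xi$, and therefore $Z=\overline S\xi$, with the closure taken in $M$.
Since $\overline S\subset u\circ S$, applying $u$ gives $G\xi=(\cl S)\xi$.

The image $L$ of the $\tau$-compact group $G_\xi$ in the compact Hausdorff group $K=G/H^1$ is closed.
The set of $H^1$-orbits in $G\xi$ can be identified with the Hausdorff space $K/L$, on which $G$ acts by homeomorphisms.
The quotient map $G\to K/L$ is $\tau$-continuous and maps $\cl S$ onto $K/L$, so the image of $S$ is dense.
An element of $G_y$ fixes this dense set pointwise, and hence it fixes every $H^1$-orbit in $G\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pd}]
Let $w_1,w_2,\dots$ be the non-trivial reduced words in two letters.
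Suppose that $w(p,q)x\neq x$ for such a word $w$ and some $p,q\in G$ and $x\in uX$.
We call the finite tuple of all points visited while $w(p,q)$ is applied to $x$, one letter at a time and including both ends, a \emph{witness} for $w$ and $(p,q)$.
It is also a witness for $w$ and every pair which agrees with $(p,q)$ on it.

Put $p_0=q_0=u$.
If either conclusion of the theorem fails, we shall construct pairs $(p_k,q_k)$ and witnesses $\zeta_k$ for $w_k$ and $(p_k,q_k)$, such that $(p_k,q_k)$ agrees with $(p_{k-1},q_{k-1})$ on $\zeta_1,\dots,\zeta_{k-1}$.
The $\tau$-closed cosets $p_kG_{(\zeta_1,\dots,\zeta_k)}$ then decrease, and by compactness they have a common element $p$.
Define $q$ in the same way.
No $w_k(p,q)$ acts trivially on $uX$, so $p$ and $q$ generate a free subgroup of $\G(X)$, a contradiction.

Suppose first that the height is infinite.
At step $k$ put $z=(\zeta_1,\dots,\zeta_{k-1})$ and $y=(z,p_{k-1}z,q_{k-1}z)$.
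By Proposition \ref{prop:key} there is $x\in uX$ with $H^1x\subset G_y\,x$.
Apply Lemma \ref{l:words} to $w_k$, with $n=1$ and $g=(p_{k-1},q_{k-1})$.
The orbit given by the lemma has more than one point, so some admissible pair $(p_k,q_k)$ satisfies $w_k(p_k,q_k)x\neq x$.
By the choice of $y$ an admissible pair agrees with $(p_{k-1},q_{k-1})$ on $z$.

Suppose now that $\G^1(X)$ has no law.
For every $k$ choose $a_k,b_k\in H^1$ and a witness $\xi_k$ for $w_k$ and $(a_k,b_k)$.
The set
\begin{equation*}
P=\{g\in G: g\zeta\in H^1\zeta\text{ for all }k\text{ and all }\zeta\in G\xi_k\}
\end{equation*}
is a subgroup containing $H^1$.
By Lemma \ref{l:param} it also contains $G_{y_0}$ for a suitable tuple $y_0$.
We keep $p_k$ and $q_k$ in $P$.
At step $k$ put $y=(y_0,\zeta_1,\dots,\zeta_{k-1})$.
Proposition \ref{prop:key} with $F=G$ gives $\zeta_k=g\xi_k$ with $H^1\zeta_k\subset G_y\,\zeta_k$.
This tuple is a witness for $w_k$ and the pair $a=ga_kg^{-1}$, $b=gb_kg^{-1}$ of elements of $H^1$.
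Since $p_{k-1}^{-1}a\in P$, there is $\kappa\in G_y$ with $\kappa\zeta_k=p_{k-1}^{-1}a\zeta_k$.
The element $p_k=p_{k-1}\kappa$ lies in $P$, agrees with $p_{k-1}$ on the earlier witnesses, and agrees with $a$ on $\zeta_k$.
We obtain $q_k$ from $b$ in the same way.
\end{proof}

An extension of a group with a law by another such group again has a law, and for Abelian $T$ the group $\G(X)/\G^1(X)$ is Abelian.
This yields the following structure theorem.

\begin{cor}
For a point-distal metric flow of an Abelian group the following are equivalent:
\begin{enumerate}
\item $\G(X)$ has no free subgroup.
\item $\G(X)$ has a law.
\item $X$ has finite height, and each of the compact groups $\G^n(X)/\G^{n+1}(X)$ has a law.
\end{enumerate}
\end{cor}

To pass from a law to solvability we have to exclude finite groups from the tower, and this is where distality and compact generation enter.
The following lemma is a relative form of a theorem of Sacker and Sell \cite{SS}; see \cite{MWW} for related results.
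Donoso (\cite{Do}, Lemma 4.4) used the absolute form in a similar way.

\begin{lemma}\label{l:finite}
Let $T$ be compactly generated.
If $\pi:Z\to Y'$ is an extension of minimal flows by a finite group $F$, and $\psi:Y'\to Y$ is an equicontinuous extension, then $\psi\pi$ is equicontinuous.
\end{lemma}

\begin{proof}
Let $C\subset T$ be a compact symmetric generating set which contains the identity.
Let $\alpha_0$ be a closed entourage of $Z$ containing no pair $(z,fz)$ with $1\neq f\in F$.
There are arbitrarily small open entourages $\alpha$ with $C\alpha\subset\alpha_0$.
For such an $\alpha$ the compact set $(\pi\times\pi)(\alpha_0\setminus\alpha)$ misses the diagonal, so its complement $\gamma$ is an entourage of $Y'$.
Let $\gamma'$ correspond to $\gamma$ by the equicontinuity of $\psi$.

Consider a pair $(z,z')\in\alpha$ with $\psi\pi z=\psi\pi z'$ and $(\pi z,\pi z')\in\gamma'$.
If $t(z,z')\in\alpha$ and $c\in C$, then $ct(z,z')$ lies in $\alpha_0$ and projects into $\gamma$, whence it lies in $\alpha$.
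By induction on the word length, $t(z,z')\in\alpha$ for all $t\in T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tits}]
We work with the minimal distal flow $(\E,T)$, whose Ellis group is $\E$.
Suppose that its height is infinite.
For each $n$ choose a function $f_n\in C(\E)$ which separates the identity from some element of $\G^n(\E)$.
Since $T$ is $\sigma$-compact, the translates of the $f_n$ generate a separable closed subalgebra of $C(\E)$.
The corresponding factor $Y$ is a minimal distal metric flow of infinite height.
By Theorem \ref{th:pd} the quotient $\G(Y)$ of $\E$ has a free subgroup, contrary to the hypothesis.
Thus the height is finite.

The groups $K_n$ of Fact \ref{f:tower} are connected for $n\geq1$.
For otherwise $K_n$ has a proper open normal subgroup $K'$, and $(\E/H^{n+1})/K'$ is an extension of $\E/H^n$ by a non-trivial finite group.
By Lemma \ref{l:finite} it is an equicontinuous extension of $\E/H^{n-1}$, which contradicts the maximality of $\E/H^n$.

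A non-Abelian compact connected group has a non-Abelian compact connected Lie quotient.
The latter contains $SU(2)$ or $SO(3)$, and hence a free subgroup.
Since each $K_n$ is a quotient of a subgroup of $\E$, the groups $K_n$ with $n\geq1$ are Abelian, and so is the identity component of $K_0$.
The preimage in $\E$ of this component is a solvable normal subgroup with profinite quotient.
Finally, $T$ has a continuous dense image in the topological group $K_0$.
Hence $K_0$ is solvable, connected or Abelian whenever $T$ is, and the last statement follows.
\end{proof}

We turn to free subsemigroups and to the case $T=\Z$, where we write $\varphi$ for the generating homeomorphism.
A minimal metric flow has a maximal pro-nilfactor of each order $d$ (\cite{HKM}, \cite{SY}).
Their inverse limit, the \emph{maximal infinite-step pro-nilfactor}, is an inverse limit of minimal nilsystems (\cite{DDMSY}, Theorem 3.6).
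We need three further results.

\begin{fact}\label{f:nil}
\begin{enumerate}
\item \textup{(\cite{Do}, Theorem 1.1)} The enveloping group of a pro-nilsystem of order $d$ is nilpotent of class at most $d$.
\item \textup{(\cite{QZ}, Theorem 1.2)} The Furstenberg tower of a minimal nilsystem consists of its maximal factors of orders $1,2,\dots$. In particular, a minimal nilsystem of height at most $h$ has order at most $\max(h,2)$.
\item \textup{(\cite{GHSWY}, Theorem A)} Let $\pi:X\to Y$ be the maximal infinite-step pro-nilfactor of a minimal metric flow.
There are almost one-to-one extensions $\sigma:X^*\to X$ and $\rho:Y^*\to Y$ of minimal metric flows, and an open homomorphism $\pi^*:X^*\to Y^*$ with $\rho\pi^*=\pi\sigma$, which have the following property.
For every $D\geq2$ and every $x^*$ in a residual subset of $X^*$, the closure of $\{(\varphi^jx^*,\varphi^{2j}x^*,\dots,\varphi^{Dj}x^*):j\in\Z\}$ is a union of fibers of $\pi^*\times\dots\times\pi^*$.
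\end{enumerate}
\end{fact}

The closure in (3) contains $(x^*,\dots,x^*)$.
For generic $x^*$ the fiber of $\rho$ through $\pi^*x^*$ is a single point, and then $\sigma$ maps the $\pi^*$-fiber of $x^*$ onto the $\pi$-fiber of $\sigma x^*$.
Hence there is a dense set $X_0\subset X$ such that
\begin{equation}\label{eq:sat}
(\pi^{-1}\pi x)^D\subset\overline{\{(\varphi^jx,\varphi^{2j}x,\dots,\varphi^{Dj}x):j\in\Z\}}\qquad\text{for all }x\in X_0,\ D\geq2 .
\end{equation}

\begin{theorem}\label{th:mw}
Let $(X,\Z)$ be a point-distal metric flow.
Then either $\G(X)$ has a free subsemigroup, or $X$ is an almost one-to-one extension of a pro-nilsystem of finite order and $\G(X)$ is nilpotent.
\end{theorem}

The idea is to let two elements of $G$ act on an array of points as the two shifts of $\Z^2$, and then to disturb one of them at isolated sites.
Let $e_1,e_2$ be the standard basis of $\Z^2$.

\begin{lemma}\label{l:array}
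Let $(X,\Z)$ be a point-distal metric flow which is not an almost one-to-one extension of its maximal infinite-step pro-nilfactor.
Then there are points $\omega_v\in uX$, $v\in\Z^2$, and elements $p_0,q_0\in G$ with
\begin{equation*}
p_0\omega_v=\omega_{v+e_1},\qquad q_0\omega_v=\omega_{v+e_2}\qquad\text{for all }v,
\end{equation*}
such that for every $S\subset\Z^2$ some $\kappa\in G$ satisfies $\{v:\kappa\omega_v\neq\omega_v\}=S$.
\end{lemma}

\begin{proof}
Let $d$ be a metric on $X$ and $\pi:X\to Y$ the factor in question.
There is $\varepsilon>0$ such that all fibers of $\pi$ have diameter greater than $2\varepsilon$.
Indeed, suppose that there are arbitrarily small fibers.
Finitely many translates of any non-empty open subset of $Y$ cover $Y$, so for each $\delta>0$ the open set of points with a fiber of diameter less than $\delta$ is dense.
By Baire's theorem some fiber is then a single point.

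For $x\in X$ and $m\in\Z^2$ put $A(x,m)=(\varphi^{v\cdot m}x)_{v\in\Z^2}$, and let $\Omega$ be the closure of the set of these arrays in $X^{\Z^2}$.
We claim that a generic $\omega\in\Omega$ has the following three properties.
\begin{itemize}
\item[(a)] Every $\omega_v$ is a distal point.
\item[(b)] For $i=1,2$, every finite $W\subset\Z^2$ and every $\delta>0$, there is $t\in\Z$ with $d(\varphi^t\omega_v,\omega_{v+e_i})<\delta$ for all $v\in W$.
\item[(c)] For all finite $S\subset W\subset\Z^2$ and every $\delta>0$, there is $t\in\Z$ with $d(\varphi^t\omega_v,\omega_v)<\delta$ for $v\in W\setminus S$ and $d(\varphi^t\omega_v,\omega_v)>\varepsilon$ for $v\in S$.
\end{itemize}
Varying $x$ in $A(x,m)$ shows that the projections $\omega\mapsto\omega_v$ are semi-open, which gives (a).
Properties (b) and (c) each amount to countably many open conditions.
Those in (b) hold at every $A(x,m)$, with $t=m_i$.

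It remains to show that each condition in (c) is satisfied somewhere in a given non-empty open set $O\subset\Omega$.
Choose $A(x,m)\in O$ with $x\in X_0$.
Enlarging $W$, we may assume that $O$ contains every element of $\Omega$ which is close enough to $A(x,m)$ on $W$.
For $v\in S$ choose $x_v\in\pi^{-1}\pi x$ with $d(\varphi^{v\cdot m}x_v,\varphi^{v\cdot m}x)>\varepsilon$, and for $v\in W\setminus S$ put $x_v=x$.
Choose $a\in\Z^2$ and $c\in\Z$ so that the integers $c_v=v\cdot a+c$, $v\in W$, are distinct and positive, and let $b$ be an integer larger than all of them.
The $2|W|$ numbers $c_v$ and $c_v+b$ are distinct.
By \eqref{eq:sat} there is a sequence $j_k$ with
\begin{equation*}
\varphi^{c_vj_k}x\to x,\qquad\varphi^{(c_v+b)j_k}x\to x_v\qquad\text{for all }v\in W.
\end{equation*}
The arrays $\omega^k=A(\varphi^{cj_k}x,m+j_ka)$ satisfy $\omega^k_v\to\varphi^{v\cdot m}x$ and $\varphi^{bj_k}\omega^k_v\to\varphi^{v\cdot m}x_v$ for $v\in W$.
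For large $k$ the array $\omega^k$ therefore lies in $O$ and satisfies the condition with $t=bj_k$.
This proves the claim.

Fix $\omega$ with (a)--(c).
By (a) all $\omega_v$ lie in $uX$, and then (b) and the compactness of $\beta\Z$ give $p_0$ and $q_0$.
Given $S\subset\Z^2$, property (c) and compactness give $s\in\beta\Z$ which fixes $\omega_v$ for $v\notin S$ and moves it by at least $\varepsilon$ for $v\in S$.
Put $\kappa=usu$; it fixes $\omega_v$ for $v\notin S$.
The point $\kappa\omega_v=u(s\omega_v)$ is proximal to $s\omega_v$.
For $v\in S$ it thus differs from the distal point $\omega_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mw}]
Let $\pi:X\to Y$ be the maximal infinite-step pro-nilfactor, and suppose first that $\pi$ is almost one-to-one.
Then $\pi$ is a proximal extension, so it maps $uX$ bijectively and $G$-equivariantly onto $Y$, and $\G(X)\cong\E(Y,\Z)$.
If this group has no free subsemigroup, then $Y$ has a finite height $h$ by Theorem \ref{th:pd}.
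Thus $Y$ is an inverse limit of minimal nilsystems of height at most $h$.
By Fact \ref{f:nil} it is a pro-nilsystem of finite order, and $\G(X)$ is nilpotent.

Now suppose that $\pi$ is not almost one-to-one.
Call a pair of positive words in the letters $a,b$ \emph{critical} if the first has leftmost letter $a$, the second has leftmost letter $b$, and each letter occurs equally often in both.
Two elements of a group which do not generate a free semigroup satisfy a critical relation.
To see this, take a relation $U=V$ between distinct positive words and cancel their common left part.
If both words remain non-empty, use $UV=VU$.
If $V$ becomes empty, use $Uc=cU$, where $c$ is the letter with which $U$ does not begin.

Enumerate the critical pairs as $(U_k,V_k)$.
Read from right to left, with a step $e_1$ for $a$ and a step $e_2$ for $b$, the words $U_k$ and $V_k$ describe two lattice paths from a point $v_k\in\Z^2$ to a common endpoint $z_k$.
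Choose the $v_k$ so that the rectangles with opposite corners $v_k$ and $z_k$ are pairwise disjoint.
Apply Lemma \ref{l:array} with $S=\{z_k-e_1:k\geq1\}$, and put $p=p_0\kappa$ and $q=q_0$.
Then $p\omega_v=\omega_{v+e_1}$ holds exactly for $v\notin S$.

The path of $V_k$ reaches the top row of its rectangle only at its last step, so it avoids $S$.
The path of $U_k$ meets $S$ only at the starting point of its last step.
Therefore
\begin{equation*}
U_k(p,q)\,\omega_{v_k}=p\,\omega_{z_k-e_1}\neq\omega_{z_k}=V_k(p,q)\,\omega_{v_k}.
\end{equation*}
No critical relation holds, and $p,q$ generate a free subsemigroup of $\G(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tri}]
Here $\G(X)=\E(X,\Z)$, and an almost one-to-one homomorphism defined on $X$ is an isomorphism.
Nilpotent groups have no free subsemigroups (cf.\ \cite{Ro}).
By Theorem \ref{th:mw} and Fact \ref{f:nil}, the absence of free subsemigroups is therefore equivalent to each of the two statements in (1).

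If $\E(X,\Z)$ has no free subgroup, then by Theorem \ref{th:tits} it is solvable.
As a flow it is then a finite tower of Abelian group extensions, the first group $K_0$ being monothetic, and $X$ is a factor of it.
Conversely, let $Z\to Y$ be an extension of distal flows by an Abelian group $K$.
An element of $\E(Z,\Z)$ which acts trivially on $Y$ commutes with $K$, so it acts on each fiber as a translation by an element of $K$.
The kernel of $\E(Z,\Z)\to\E(Y,\Z)$ is thus Abelian.
By induction every factor of a finite tower of Abelian group extensions has a solvable enveloping group, which has no free subgroup.
\end{proof}

\begin{example}
Furstenberg's minimal skew product on the $2$-torus which is not uniquely ergodic \cite{Fu61} belongs to case (2) of Theorem \ref{th:tri}, since pro-nilsystems are uniquely ergodic.
The map of Example \ref{ex:weyl} with infinitely many coordinates has infinite height.
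It belongs to case (3), although its enveloping group is an inverse limit of nilpotent groups.
\end{example}

\begin{remarks*}
For a distal flow of a compactly generated solvable group, Theorem \ref{th:tits} shows that $\E(X,T)$ is amenable as a discrete group if and only if it is solvable.
For other acting groups our argument says nothing about the profinite quotient, since every profinite group with a dense finitely generated subgroup is itself the enveloping group of an equicontinuous flow.

Point-distality cannot be omitted from Theorems \ref{th:words}, \ref{th:pd} and \ref{th:mw}.
There are weakly mixing minimal homeomorphisms for which every pair of points from different orbits has a dense orbit in $X\times X$ (cf.\ \cite{We}).
For these $uX$ is a single orbit and $\G(X)\cong\Z$.
The countable compact groups $\G^n(X)/\G^{n+1}(X)$ are finite, so the height is infinite.

We do not know whether Theorem \ref{th:mw} holds for all minimal homeomorphisms when free subsemigroups are sought in the whole of $\E(X,\Z)$ rather than in $\G(X)$.
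\end{remarks*}

\end{document}
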